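# Arithmetic Bertini theorems without the abc conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that a regular quasi-projective scheme, flat over $\mathbb Z$, has regular hypersurface sections if it has dimension 2, or dimension 3 and reduced fibres. In every dimension we obtain regular complete intersection curves, regular complete intersection surfaces when the fibres are reduced, and Bertini's theorem for normality. The main new tool is a form of Belyi's reduction that stays finite over $\mathbb Z$.

## 1. Introduction

An *arithmetic variety* is here a nonempty reduced locally closed subscheme $X\subset\mathbb P^r_{\mathbb Z}$ that is flat over $\mathbb Z$ and of pure dimension. Dimension is absolute, so a model of a curve has dimension 2. We write $\bar X$ for the closure and $X_p$ for the fibre at $p$. "Sufficiently divisible" means every positive multiple of some integer.

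The arithmetic Bertini problem asks whether a regular $X$ has a regular hypersurface section defined over $\mathbb Z$.

### Previous results

Over a discrete valuation ring the answer is yes, by Jannsen–Saito [JS] and, in general, Ghosh–Krishna [GK]. See [B+] for other local bases. Ghosh and Krishna also treat normality and Serre's conditions, and ask for such theorems over more general bases. Over $\mathbb Z$ the best results were the following.

- Poonen [P, Theorem 5.1] proved that regular sections have density $\zeta_X(\dim X+1)^{-1}$, assuming the abc conjecture and an auxiliary conjecture.
- Bhargava, Shankar and Wang [BSW] proved the density statement unconditionally for $X=\mathbb P^1_{\mathbb Z}$, with forms ordered by height.
- Xiaozong Wang [W] found, for projective $X$, sections of degree $d$ that are regular above the primes $p\le e^{\varepsilon d}$.
- Autissier [A] obtained good sections after a finite extension of the ground ring. Charles [C] proved a Bertini theorem for irreducibility.

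The obstacle is to control square factors of a discriminant of large degree. Squarefree values of general one-variable polynomials are understood only up to degree 3, with degree 4 treated in the recent preprint [O]. To our knowledge, the existence of even one regular section had not been established for arbitrary arithmetic surfaces, or for arbitrary semistable threefolds.

### New results

Throughout, $T\subset\bar X$ is any finite set of closed points.

**Theorem A.** *Let $X$ be a regular arithmetic variety of dimension 3 whose fibres over $\mathbb Z$ are reduced. For every sufficiently divisible $d$ there are infinitely many hypersurfaces $H$ of degree $d$, disjoint from $T$, such that $X\cap H$ is a regular arithmetic variety of dimension 2.*

This covers all smooth quasi-projective surfaces over $\mathbb Z[1/N]$ and all semistable ones over $\mathbb Z$.

**Theorem B.** *Let $X$ be any regular arithmetic variety of dimension 2, and let $T_0\subset X\setminus T$ be a finite set of closed points. For every sufficiently divisible $d$ there are infinitely many $H$ of degree $d$, containing $T_0$ and disjoint from $T$, such that $X\cap H$ is a regular arithmetic variety of dimension 1. It can be taken irreducible if $X$ is.*

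**Theorem C.** *Let $X$ be a regular arithmetic variety of any dimension $m\ge2$.*

1. *Every finite set of closed points of $X$ lies on a regular curve $X\cap H_1\cap\dots\cap H_{m-1}$. If $X$ is irreducible and projective, this curve can be taken to be $\operatorname{Spec}\mathcal O_L$ for a number field $L$.*
2. *If $m\ge3$ and the fibres of $X$ are reduced, some $X\cap H_1\cap\dots\cap H_{m-2}$ is a regular arithmetic variety of dimension 2.*

**Theorem D.** *Every normal arithmetic variety of dimension $m\ge2$ has a normal hypersurface section of dimension $m-1$. The same holds with "normal" replaced by $(R_a+S_b)$ whenever $a\le m-2$ or $m=2$.*

**Theorem E.** *Every projective arithmetic variety of dimension 2 with smooth generic fibre has a finite morphism to $\mathbb P^1_{\mathbb Z}$ whose generic fibre is branched only over points of $\mathbb P^1(\mathbb Q)$.*

These are existence theorems. We do not prove Poonen's density formula. For a single hypersurface in dimension at least 4, or in a threefold with non-reduced fibres, we obtain regularity only outside finitely many closed points (Lemma 7.1).

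### Method

Theorem B follows fairly directly from the tail estimate of [BSW], by pulling back along a finite map to $\mathbb P^1_{\mathbb Z}$.

For a threefold we use sections $\Phi^K=G(x_0,x_1)$. We construct $\Phi$ so that its critical values along the fibres of the pencil $(x_0:x_1)$ are binary forms $s_j$ over $\mathbb Q$. Regularity is then governed by the binary forms $G-s_j^K$, to which [BSW] applies.

Making critical values rational is the first step in Belyi's theorem [B]. Paranjape [Pa] used it for surfaces over fields, and Kedlaya [K] used rational critical points to construct squarefree discriminants. Belyi's procedure introduces denominators, and these would force singularities at the base points of our pencil. Sections 4 and 5 remove the denominators. At the remaining bad primes we use $p$-th powers, in the spirit of Gabber [G].

## 2. Preliminaries

Forms have integer coefficients unless stated otherwise, and $Z(f)$ is the zero scheme of $f$. We call $f$ *singular on $V$* at a closed point $P$ if $f\in\mathfrak m_{V,P}^2$. Nonsingularity on a subscheme implies nonsingularity on the ambient scheme at the same point. It is also preserved by étale pullback. If $X$ is regular and $f$ is nowhere singular on $X$, then $X\cap Z(f)$ is regular.

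We always enlarge $T$ to meet the closure of each component of $\bar X_{\mathbb Q}\setminus X_{\mathbb Q}$. Hypersurfaces avoiding $T$ then meet $X_{\mathbb Q}$.

**Lemma 2.1.** *Let $\mathcal B\subset\mathbb A^N_{\mathbb Z}$ be constructible, with $\mathcal B_{\mathbb Q}$ of codimension at least 2. Suppose $\mathbb F_p^N\not\subset\mathcal B$ for every $p$. Then the points of $\mathbb Z^N$ whose reductions all lie outside $\mathcal B$ are Zariski dense in $\mathbb A^N_{\mathbb Q}$. This remains true if reductions outside $\mathcal B$ are prescribed at finitely many primes.*

*Proof.* Let $\Omega\supset\mathcal B_{\mathbb Q}$ be a proper closed subset, and choose $a\in\mathbb Z^N\setminus\Omega$. Its reductions avoid $\mathcal B$ outside a finite set of primes $\Sigma$, which we take to include the prescribed primes.

Choose $b\in\mathbb Z^N$ with suitable reductions at $\Sigma$, such that the line through $a$ and $b$ misses $\mathcal B_{\mathbb Q}$. This is possible by the codimension hypothesis. The line meets $\mathcal B$ only above a finite set of primes $\Sigma'$. Take $a+\lambda(b-a)$ with $\lambda\equiv1$ modulo the primes of $\Sigma$ and $\lambda\equiv0$ modulo those of $\Sigma'\setminus\Sigma$. Only finitely many such points lie in $\Omega$. ∎

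**Lemma 2.2.** *Let $V$ be an integral subscheme of positive dimension in projective space over a perfect field.*

1. *The forms of degree $e$ vanishing on $V$ have codimension at least $e+1$.*
2. *If $g$ has degree $e$ and $g|_V\ne0$, the forms $f$ of degree $e$ with $d(f/g)|_V=0$ have codimension at least $e/2$.*

*Proof.* Some ratio $u$ of coordinates has $du|_V\ne0$. The polynomials in $u$ of degree at most $e$ give a space of forms of dimension $e+1$ that restricts injectively to $V$. If two nonzero such polynomials satisfy the condition in (2), their ratio has derivative zero. Their degrees are then congruent modulo the characteristic. So these polynomials form a space of dimension at most $e/2+1$. ∎

Consequently Lemma 2.1 applies, for large $e$, if in every characteristic we exclude $O(e)$ subspaces of these types, with a uniform constant. Our conditions will concern dimensions of fibres and smooth loci, so they are constructible.

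The next fact is standard; see [GLL] for general versions.

**Lemma 2.3.** *If $Z\subset\mathbb P^r_{\mathbb Z}$ is closed and finite over $\mathbb Z$, then in every sufficiently divisible degree some form has no zero on $Z$.*

*Proof.* The group $\operatorname{Pic}Z$ is finite. Lift a trivialization of a high power of $\mathcal O_Z(1)$ by Serre vanishing. ∎

## 3. A sieve on the line, and arithmetic surfaces

Our one deep analytic input is the following case of [BSW, Theorem 5].

**Theorem 3.1 (Bhargava–Shankar–Wang).** *Fix $n\ge3$. The number of integral binary forms of degree $n$, with coefficients bounded by $B$, whose discriminant is divisible by $p^2$ for some prime $p>B^{1/2}$, is $o(B^{n+1})$.*

**Proposition 3.2.** *Let $\mathcal C\subset\mathbb P^1_{\mathbb Z}$ be the reduced closure of a finite set of closed points of $\mathbb P^1_{\mathbb Q}$ of total degree $\delta$. Let $J$ be a finite set. There is an integer $M_0$, depending only on $\mathcal C$ and $\#J$, with the following property.*

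*Let $M_0\mid M$ and $n\ge\max(3,\delta)$. Let $s_j$ $(j\in J)$ be binary forms of degree $n$ over $\mathbb Z[1/M]$. In any class modulo $M^2$, a positive proportion of integral binary forms $G$ of degree $n$ have every $G-s_j$ nonsingular, both on $\mathbb P^1$ and on $\mathcal C$, at all closed points over $\mathbb Z[1/M]$.*

*Proof.* Choose $M_0$ so that $\mathcal C$ is étale over $\mathbb Z[1/M_0]$. Fix $j$ and $p\nmid M$. The conditions at $p$ depend only on $G\bmod p^2$.

If $G-s_j\not\equiv0\pmod p$, a singular point on $\mathbb P^1$ has degree $i\le n/2$, and a given such point is singular with probability $p^{-3i}$. A point of $\mathcal C$ of degree $i$ is singular with probability $p^{-2i}$. Summing over points and over $j$, the probability of failure at $p$ is at most $\#J(\delta+4)p^{-2}$. Enlarge $M_0$ so that this is less than 1. The product of the local densities is then positive.

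It remains to bound the tail. Among $G$ with coefficients bounded by $B$, those failing at some $p$ with $P<p\le B^{1/2}$ number $O(B^{n+1}/P)$. Now consider $p>B^{1/2}$, and let $\mu$ be a common denominator of the $s_j$.

If $G-s_j$ is singular on $\mathbb P^1$ above $p$, then it either vanishes modulo $p$ or defines a non-regular finite flat $\mathbb Z_p$-scheme. In both cases $p^2\mid\operatorname{disc}(\mu G-\mu s_j)$. Theorem 3.1 bounds the number of such $G$ by $o(B^{n+1})$.

Finally let $(\alpha:\beta)$ be a point of $\mathcal C_{\mathbb Q}$, with residue field $L$ of degree $l$ and $\alpha,\beta\in\mathcal O_L$. The map $G\mapsto\mu(G-s_j)(\alpha,\beta)$ is $O(B^{n+1-l})$-to-one. Its values are elements of $\mathcal O_L$ whose conjugates are $O(B)$. A singular point on this component of $\mathcal C$ puts the value in $\mathfrak p^2$ for some $\mathfrak p\mid p$. By finiteness of the class group and the unit theorem, an ideal $\mathfrak a$ contains $O(B^l/N\mathfrak a)$ nonzero elements of that size. Summing over $N\mathfrak p>B^{1/2}$, and adding the value zero, gives $o(B^{n+1})$ forms. ∎

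**Proof of Theorem B.** By Lemmas 2.1 and 2.2, choose a form $y$, of degree $e$, that vanishes on no component of any fibre of $\bar X$ and at no point of $T_0$. Then $Z=\bar X\cap Z(y)$ is finite over $\mathbb Z$. For large and sufficiently divisible $w$, choose $z_0$ of degree $we$ with no zero on $Z$.

Among the forms $z$ agreeing with $z_0$ on $Z$, we choose one such that:

- $d(z/y^w)\ne0$ on every component of every $(X_p)_{\rm red}$;
- for primes $p$ below $T_0$, the form $z$ is nowhere singular on $X_p$, vanishes on $T_0\cap X_p$, and has no zero on $T\cap\bar X_p$.

Since we may add any multiple of $y$, the first condition excludes boundedly many affine subspaces of codimension at least $(w-1)e/2$ in each characteristic. For the second we use [GK, Corollary 4.10]: over a finite field, a positive proportion of the forms of large degree have a prescribed restriction to a finite subscheme and are nonsingular on a given subscheme at all other closed points. We prescribe the restriction to $Z_p$, to $T$, and to the first-order neighbourhood of $T_0$. Lemma 2.1 now gives $z$.

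The map $t=(y^w:z):\bar X\to\mathbb P^1_{\mathbb Z}$ is finite. Choose $\mathcal C$ and a multiple $M$ of $M_0$ such that, over $\mathbb Z[1/M]$, the map $t|_X$ is étale outside $t^{-1}\mathcal C$ and $(X\cap t^{-1}\mathcal C)_{\rm red}\to\mathcal C$ is étale. Include in $M$ the primes below $T\cup T_0$. We take $f=G(y^w,z)$ with $G$ of any large degree $n$.

For $p\mid M$, the map $(X_p)_{\rm red}\to\mathbb P^1_{\mathbb F_p}$ is étale outside finitely many fibres. Prescribe $G\bmod p$ to be irreducible, unless $p$ lies below $T_0$. In that case prescribe the second variable times an irreducible form. For large $n$, the zero of the irreducible form avoids the exceptional fibres and $t(T)$. So $f$ has the required properties above $p$.

Proposition 3.2, with the single form $s=0$, handles all other primes for a positive proportion of these $G$. Such $G$ are primitive, so the section is flat.

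If $X$ is irreducible, the variety $\{(P,G):G(t(P))=0\}$ is a vector bundle over $X_{\mathbb Q}$, hence integral. By the density form of Hilbert's irreducibility theorem, the section is irreducible for $G$ outside a set of density zero. ∎

## 4. Belyi reduction with monic polynomials

Let $A$ be $\mathbb Z[x_0,x_1]$ with its usual grading, or $\mathbb Z$ with the trivial grading. Let $\bar A$ be its integral closure in an algebraic closure of $\operatorname{Frac}A$. Give a variable $v$ a weight, equal to zero if $A=\mathbb Z$.

Call a nonconstant polynomial in $A[v]$ *admissible* if it is monic in $v$ and homogeneous. Compositions of admissible polynomials, with matching weights, are admissible. The image of the root multiset of one admissible polynomial under another is again the root multiset of an admissible polynomial, as one sees from the resultant. Derivatives below are taken with respect to $v$.

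**Proposition 4.1.** *For every admissible $F$ there is an admissible $\Psi$ that maps all roots of $F\Psi'$ into $\operatorname{Frac}A$.*

*Proof.* Call the root multiset $S$ of an admissible polynomial *solvable* if such a $\Psi$ exists. By the chain rule, $S$ is solvable if there is an admissible $\varphi$ such that $\varphi(S)$ and the critical values of $\varphi$ lie in the union of $\operatorname{Frac}A$ and a solvable set.

Call $S$ *$m$-small* if each element has a power in $m\bar A$. The map $v\mapsto v^M$ has no critical value other than zero. So we may replace an $m$-small set by one contained in $m^c\bar A$, for any $c$.

*Reduction to 2-small sets.* Put $N=2\deg F+1$ and
$$\varphi=NvF^2-(N-1)v^N .$$
Both $\varphi$ and $\varphi'/N$ are admissible. Modulo 2 they equal $vF^2$ and $F^2$. Hence $\varphi$ maps the roots of $F\varphi'/N$ into $2\bar A$.

*Induction for 2-small sets.* Let $k=\deg F$. The case $k=1$ is trivial. Let $m$ be the odd part of $k$, let $N>mk$ be a power of 2, and put $b=N-mk$. Then $\gcd(b,m)=1$. We may assume $S\subset2N\bar A$.

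The polynomial $\varphi=v^bF^m$ maps $S$ to zero, and
$$\varphi'=Nv^{b-1}F^{m-1}F_1,\qquad F_1=\frac{bF+mvF'}{N}.$$
Here $F_1$ is admissible and congruent to $v^k$ modulo 2. A root $\gamma$ of $F_1$ is therefore 2-small. It also satisfies $bF(\gamma)=-m\gamma F'(\gamma)$, so $F(\gamma)\in m\bar A$. Thus the $k$ values $\varphi(\gamma)$ are $2k$-small.

After a power map these values lie in $2k\bar A$. Let $F_2$ be the admissible polynomial of degree $k$ having them as roots. It maps them to zero. Moreover $F_2'/k$ is admissible, and modulo 2 we have $F_2\equiv v^k$ and $F_2'/k\equiv v^{k-1}$. So the critical values of $F_2$ form a 2-small multiset of size $k-1$, which is solvable by induction. ∎

For $A=\mathbb Z[x_0,x_1]$, the resulting values are rational roots of a monic homogeneous polynomial over $\mathbb Q[x_0,x_1]$. They are therefore binary forms over $\mathbb Q$ of degree equal to the weight of $\Psi$.

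## 5. Belyi reduction over $\mathbb Z$

Proposition 4.1 needs integral input. A divisor in $\mathbb P^1_{\mathbb Z}$ may meet every section, so a change of coordinate need not make it integral. The following result overcomes this.

**Proposition 5.1.** *Let $S\subset\mathbb P^1_{\mathbb Z}$ be closed and finite over $\mathbb Z$. For every sufficiently divisible $k$ there are binary forms $Q,h$, of degrees $k$ and $Nk$ for some $N\ge1$, with no common zero on $\mathbb P^1_{\mathbb Z}$, such that:*

1. *$Q$ has no zero on $S$;*
2. *$Q$ is separable over $\mathbb Q$ and has at least $k-2$ simple geometric zeros modulo every prime;*
3. *every finite critical value of $h/Q^N$ is rational or an algebraic integer.*

We prescribe critical points by linear equations, using two elementary principles.

**(L)** A rational linear system that is solvable over every $\mathbb Z_p$ is solvable over $\mathbb Z$. This follows from Smith normal form.

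**(C)** Suppose a linear system over $\mathbb Q_p$ depends continuously on parameters, and its linear part is surjective at one parameter value. Then each solution at that value deforms to a nearby solution at nearby values.

**Lemma 5.2.** *Let $\Sigma$ be a finite set of primes and $S$ a finite Galois-stable set of algebraic numbers, integral outside $\Sigma$. Suppose that for each $p\in\Sigma$ all elements of $S$ have the same absolute value in $\bar{\mathbb Q}_p$. Then there is a nonconstant monic $\varphi\in\mathbb Z[v]$ such that each element of $\varphi(S)$, and each critical value of $\varphi$, is rational or an algebraic integer.*

*Proof.* Induct on $k=\#S$. We may assume that $k\ge2$, that $\Sigma\neq\emptyset$, and that the common absolute values exceed 1. After a power map, we may also assume that for each $p\in\Sigma$ there is $c=c_p\in\mathbb Q_p$ with
$$|c/\beta-1|\le\frac1{2k}\qquad(\beta\in S).$$
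Put $F=\prod_{\beta\in S}(v-\beta)$, and let $N$ be a high power of $\prod_{p\in\Sigma}p$.

*A local model at $p\in\Sigma$.* Let $B(s)\in\mathbb Q_p[s]$ be the remainder of $(1+s)^N$ modulo $\prod_\beta(s-c/\beta+1)$. We have $|\binom Nj|\le j|N|$ for $j\ge1$. For $j\ge k$, the coefficients of the remainder of $s^j$ have absolute value at most $(2k)^{-(j-k+1)}$. Hence $B$ differs from $\sum_{j<k}\binom Njs^j$ by a polynomial whose coefficients have absolute value less than $|N|$. It follows that
$$\frac{NB-(1+s)B'}{N}\equiv\binom{N-1}{k-1}s^{k-1}\equiv(-s)^{k-1}\pmod p.\tag{5.1}$$

Set
$$\varphi_p(v)=v^N\,\frac{B(c/v-1)}{B(-1)}.$$
This is a monic polynomial, constant on $S$. It lies in $\mathbb Z_p[v]$ for large $N$, because $B\to1$. By (5.1), $\varphi_p'=Nv^{N-k}R_p$, where $R_p$ is monic of degree $k-1$ and all its roots have absolute value $|c|$.

*Globalization.* Fix such an $N\ge4k$. Choose a monic $R\in\mathbb Z[\Sigma^{-1}][v]$ of degree $k-1$ very close to every $R_p$. We seek a monic $\varphi\in\mathbb Z[v]$ of degree $N$ and $U\in\mathbb Z[v]$ with
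$$\varphi'=NRU,\qquad \varphi\text{ constant modulo }F.$$
For $p\notin\Sigma$, the polynomial $\varphi=v^{N-3k+2}FR^2$ gives a solution over $\mathbb Z_p$.

For $p\in\Sigma$, consider the map $U_1\mapsto\int_0^v R_pU_1$, from polynomials of degree less than $N-k$ to $\mathbb Q_p[v]$ modulo $F$ and constants. It is surjective. Indeed, Hermite interpolation gives a polynomial of degree less than $3k$ with arbitrary values on $S$ and derivative divisible by $R_p$. By (C), the solution $(\varphi_p,v^{N-k})$ for $R_p$ deforms to one for $R$, which is still integral. Now (L) gives $\varphi$ and $U$.

The set $\varphi(S)$ is a single rational number. Since $U$ is monic, its roots give integral critical values. The roots of $R$ give at most $k-1$ further critical values. They are integral outside $\Sigma$ and have absolute value $|c_p|^N$ at each $p\in\Sigma$. Apply the induction hypothesis to them and compose. ∎

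Write $\tau=y/z$ for the coordinate on $\mathbb P^1$.

**Lemma 5.3.** *For $S$ as in Proposition 5.1 and sufficiently divisible $k$, there is a monic $Q\in\mathbb Z[\tau]$ of degree $k$ whose homogenization has no zero on $S$, and such that $\deg\gcd(Q,Q')\le1$ modulo every prime.*

*Proof.* Choose a primitive binary form $Q_0$, divisible by $z$, that vanishes at all points of $S$. By Lemma 2.3 choose $Q_1$ of degree $k$ with no zero on $Z(Q_0)$. After a sign change it is monic. Consider $Q=Q_1+Q_0E$, where $E$ has $l=k+1-\deg Q_0$ coefficients.

Over $\bar{\mathbb Q}$, having two double roots or a triple root is a condition of codimension at least 2, by counting parameters. Modulo $p$, the square of a given irreducible polynomial of degree $i\le k/2$ divides $Q$ with probability at most $p^{-\min(2i,l)}$. So the probability that $Q$ is not squarefree is at most
$$\sum_{i\ge1}\frac{p^{-i}}i+2p^{k/2-l}\le\log2+2p^{k/2-l}.$$
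For large $k$ this is less than 1 for every $p$. Apply Lemma 2.1. ∎

**Proof of Proposition 5.1.** Take $Q$ from Lemma 5.3, with $k\ge3$. In characteristic 2 a repeated root contributes at least 2 to the degree of $\gcd(Q,Q')$. Hence $\Delta=\operatorname{disc}Q$ is odd, and (1) and (2) hold. Also $|\Delta|>1$: otherwise $Q$ would split over $\mathbb Z$ by Minkowski's theorem and have three distinct roots in $\mathbb F_2$.

For $p\mid\Delta$, Hensel's lemma gives
$$Q=(u^2-D_p)Q_p,\qquad u=\tau-c_p,$$
where $c_p\in\mathbb Z_p$, $|D_p|=|\Delta|$, the polynomial $Q_p$ is separable modulo $p$, and $Q_p(c_p)$ is a unit. Choose $c\in\mathbb Z$ very close to every $c_p$, and put
$$R=R_c=(\tau-c)Q+\Delta Q'.$$

*Step 1: for every root $\rho$ of $R$, the number $Q(\rho)/\Delta$ is an algebraic unit.*

The polynomial $R$ is monic. At $p\nmid\Delta$, the claim holds because $Q$ and $\Delta Q'$ are comaximal. At $p\mid\Delta$, the root $\rho$ reduces to a root of $Q$. If that root is simple, use $Q(\rho)=-\Delta Q'(\rho)/(\rho-c)$.

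Otherwise write $\rho-c_p=\eta\sqrt{D_p}$. The equation $R(\rho)=0$ becomes
$$(\eta^2-1)(\eta+\epsilon)+2\frac{\Delta}{D_p}\eta=0,\qquad \epsilon=\frac{c_p-c+\Delta Q_p'(\rho)/Q_p(\rho)}{\sqrt{D_p}}.$$
Since $|\epsilon|<1$ and $2\Delta/D_p$ is a unit, $\eta$ is integral and $\eta^2-1$ is a unit. So $|Q(\rho)|=|\Delta|$. This local argument also applies to $c=c_p$.

*Step 2: for $N$ a high power of $|\Delta|$, there are $h,U\in\mathbb Z[\tau]$ with $\deg h<3k+2$ and*
$$h\equiv1\pmod Q,\qquad NhQ'-h'Q=\frac N\Delta RU.\tag{5.2}$$

By (L) we may work over each $\mathbb Z_p$. For $p\nmid\Delta$, take $h\equiv1\bmod Q$ and $h\equiv0\bmod R^2$.

Let $p\mid\Delta$. Let $\mathcal G$ be the space of multiples of $Q$ in $\mathbb Q_p[\tau]$ of degree less than $3k+2$. Writing $h=1+Ng$ with $g\in\mathcal G$, we need
$$Q'-g'Q+NgQ'\in\Delta^{-1}R_c\,\mathbb Z_p[\tau].\tag{5.3}$$

First solve (5.3) at the parameter value $(c,N)=(c_p,0)$. The finite $\mathbb Z_p$-algebras $\mathbb Z_p[\tau]/(QR_c^2)$ and $\mathbb Z_p[\tau]/(Q)$ have the same closed points and residue fields. So their maximal étale subalgebras are identified. For the second algebra, this subalgebra is $\mathbb Z_p\times\mathbb Z_p[\tau]/(Q_p)$, and it contains $u^2/2$.

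Let $\theta$, of degree less than $3k+2$, represent the lift of $u^2/2$ to the étale subalgebra of the first algebra. Differentiation defines a derivation
$$\mathbb Z_p[\tau]/(QR_c^2)\longrightarrow\mathbb Z_p[\tau]/(R_c),$$
and every derivation kills étale subalgebras. Thus $R_c\mid\theta'$. The element $g_0=(\theta-u^2/2)/\Delta$ lies in $\mathcal G$ and satisfies
$$\Delta(Q'-g_0'Q)=R_c-\theta'Q\in R_c\,\mathbb Z_p[\tau],$$
as required.

At this parameter value, the map $g\mapsto g'Q$ from $\mathcal G$ to $\mathbb Q_p[\tau]/(R_c)$ is surjective. Indeed, $Q$ and $R_c$ are coprime over $\mathbb Q_p$ by Step 1, so $g$ can be prescribed modulo $R_c^2$. By (C), for $(c,N)$ near $(c_p,0)$ there is $g$ near $g_0$ for which $R_c$ divides the left side of (5.3). By continuity the quotient remains in $\Delta^{-1}\mathbb Z_p[\tau]$, and $Ng$ is integral. This proves Step 2.

*Step 3: the critical values.* Homogenize $h$ to degree $Nk>\deg h$. It has no common zero with $Q$, and $h/Q^N$ takes the value zero at infinity. By (5.2), the other finite critical values occur at roots of $RU$.

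Reducing (5.2) modulo $Q$ gives $U\equiv1\pmod Q$. Let $U(\rho)=0$. At a finite place where $\rho$ is integral, $Q(\rho)$ is a unit. At any other finite place, $|h(\rho)/Q(\rho)^N|<1$. So the roots of $U$ give algebraic integers.

By Step 1, the values at the roots of $R$ are integral at $p\nmid\Delta$. At $p\mid\Delta$ they all have absolute value $|\Delta|_p^{-N}$, since $h\equiv1\bmod Q$. Apply Lemma 5.2 to them, and replace $h/Q^N$ by $\varphi(h/Q^N)$. As $\varphi$ is monic and integral, the new numerator has no common zero with $Q$, and (3) holds. ∎

**Proof of Theorem E.** Lemmas 2.1–2.3 give a finite map $(y^w:z):X\to\mathbb P^1_{\mathbb Z}$, as in Section 3. Apply Proposition 5.1 to the closure $S$ of its branch points over $\mathbb Q$. The finite map $h/Q^N$ sends these points to algebraic integers. Compose with a polynomial from Proposition 4.1, for $A=\mathbb Z$, that makes all the integral branch points rational. ∎

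## 6. Proof of Theorem A

### 6.1. The pencil

Let $\mathcal V_p$ consist of the irreducible components of $X_p$ and the one-dimensional components of its non-smooth locus, all with reduced structure. Curves occur for only finitely many $p$.

By Lemmas 2.1 and 2.2, choose successively forms $y,z$ of the same large degree $e$ such that:

- $y$ vanishes on no component of any $\bar X_p$ and on no $V\in\mathcal V_p$;
- $z$ vanishes on no component of any $\bar X_p\cap Z(y)$, and $d(z/y)|_V\ne0$ for all $V\in\mathcal V_p$.

By Bézout's theorem, only $O(e)$ subspaces are excluded in each characteristic. The scheme $\bar X\cap Z(y,z)$ is finite over $\mathbb Z$. Choose $\tilde x$, of degree divisible by $e$, with no zero on it.

Let $\hat X$ be the punctured affine cone over $X$. Let $\mathcal R\subset\bar X$ be the reduced closure of the set of points of $X_{\mathbb Q}$ where $\tilde x=0$, or above which $(\tilde x,y,z):\hat X_{\mathbb Q}\to\mathbb A^3_{\mathbb Q}$ is not étale. This map is quasi-finite, hence generically étale. So all fibres of $\mathcal R$ have dimension at most 1.

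Put $x=\tilde x^j-g(y,z)$, where $j$ is large, $\deg\tilde x^j=we$, and $g$ is a binary form of degree $w$. The forms $x,y,z$ have no common zero on $\bar X$. If $x$ vanishes on an integral subvariety of positive dimension in a geometric fibre, then $(y:z)$ is nonconstant on that subvariety, and this determines $g$. So Lemma 2.1 gives $g$ such that $x$ vanishes on no $V\in\mathcal V_p$ and $\mathcal R\cap Z(x)$ is finite over $\mathbb Z$. The map $(x,y,z)$ is étale on $\hat X_{\mathbb Q}$ away from $\mathcal R$.

Apply Proposition 5.1 to the image of $\mathcal R\cap Z(x)$ under $(y:z)$, with $k$ a large multiple of $w$. Write $h=h(y,z)$ and set
$$x_0=x^{k/w},\qquad x_1=Q(y,z).$$
By construction, $x_0,x_1$ have no common zero on $\mathcal R$, and $x_0,x_1,h$ have no common zero on $\bar X$. Put $X^\circ=X\setminus Z(x_0,x_1)$ and
$$t=x_1/x_0:\ \bar X\setminus Z(x_0,x_1)\longrightarrow\mathbb P^1_{\mathbb Z}.$$

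**Lemma 6.1.** *If $k$ is large, then $dt|_V\ne0$ for all $p$ and all $V\in\mathcal V_p$.*

*Proof.* Let $V^\circ$ be the dense open set where $V$ is smooth, $xyz\ne0$, and $d\tau\ne0$ for $\tau=y/z$. The image $\tau(V^\circ)$ omits finitely many geometric points of the line. Their number is bounded independently of $p$, by spreading out the geometric components of $X_{\mathbb Q}$, and it does not depend on $k$. So for large $k$ the image contains a simple root of $Q$. Above this root, $t=Q(\tau)z^k/x_0$ has nonzero differential. ∎

For each $p$ we now fix some data depending only on the pencil and on $T$.

Let $\mathcal N_p$ be the non-smooth locus of $X_p^\circ$. The locus $\mathcal K_p\supset\mathcal N_p$ where $t:X_p^\circ\to\mathbb P^1_{\mathbb F_p}$ is not smooth has dimension at most 1. This uses Lemma 6.1 and the hypothesis that $X_p$ is reduced. Let $\Theta_p$ be the union of the components of $\mathcal K_p$ that dominate the line. Let $b_p$ bound the number of geometric points of $\Theta_p$ in a fibre of $t$.

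Choose a finite set $\Xi_p^0$ of closed points of $\mathbb P^1_{\mathbb F_p}$ containing:

- the point $x_0=0$, and all points whose residue field has at most $b_p$ elements;
- the images of $\mathcal K_p\setminus\Theta_p$ and of $(T\cap\bar X_p)\setminus Z(x_0,x_1)$;
- the images of the points $P\in\mathcal N_p$ at which $dt$ vanishes in $\Omega_{X_p}\otimes\kappa(P)$.

The last set is finite by Lemma 6.1. The same lemma shows that $t$ is quasi-finite on $\mathcal N_p$. Since $\mathcal N_p$ is empty for almost all $p$, the set
$$E=\bigl(T\setminus Z(x_0,x_1)\bigr)\cup\bigcup_p\bigl(\mathcal N_p\cap t^{-1}\Xi_p^0\bigr)$$
is finite.

### 6.2. A form with rational critical values

Take $A=\mathbb Z[x_0,x_1]$, and give $v$ the weight $N$ of Proposition 5.1.

**Lemma 6.2.** *There are an admissible $\Psi\in A[v]$, of some weight $D$, and finitely many binary forms $s_j\in\mathbb Q[x_0,x_1]$ $(j\in J)$ of degree $D$, one of them zero, such that $\Phi=\Psi(x_0,x_1,h)$ satisfies:*

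1. *$(x,x_1,\Phi):\hat X_{\mathbb Q}\to\mathbb A^3_{\mathbb Q}$ is étale outside $\bigcup_j\{\Phi=s_j\}$;*
2. *$\Phi$ vanishes on $E$.*

*Proof.* Since $x_0,x_1$ have no common zero on $\mathcal R$, its homogeneous coordinate ring is finite over $A$. So there is an admissible $F_0$ with $F_0(h)=0$ on $\mathcal R$. Put
$$F=F_0\prod_\gamma(v-\gamma x_1^N),$$
where $\gamma$ runs over the critical values of $h/Q^N$ that are algebraic integers. Then $F$ is admissible. Take $\Psi$ from Proposition 4.1. Let the $s_j$ be zero, the values of $\Psi$ at the roots of $F\Psi'$, and the forms $\Psi(\gamma x_1^N)$ for the rational critical values $\gamma$.

By the chain rule, $(x,x_1,\Phi)$ can fail to be étale only above $\mathcal R$, where the Jacobian of $(Q,h)$ with respect to $(y,z)$ vanishes, or where $\Psi'(h)=0$. In the second case $h=\gamma x_1^N$ for a finite critical value $\gamma$, because $Q$ is separable. Moreover $F\Psi'$ divides a power of $\prod_j(\Psi-s_j)$ in $\mathbb Q[x_0,x_1,v]$. This proves (1).

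For (2), choose a binary form $\sigma$ of degree $lD$, for some $l$, with no zero on $t(E)$. Choose $q\ge1$ so that $(\Phi^l/\sigma)^q$ takes only the values 0 and 1 on $E$. Compose $\Psi$ with the admissible polynomial $v^{lq}(v^{lq}-\sigma^q)$. Its critical values lie in $\{0,-\sigma^{2q}/4\}$, so (1) still holds with new forms $s_j$. ∎

We look for the section among the forms
$$f=\Phi^K-G(x_0,x_1),\qquad \deg G=n=KD.$$
Because $\Psi$ is monic, $f$ has no zero on $\bar X\cap Z(x_0,x_1)$. This is the purpose of Sections 4 and 5. That set meets every component of every $\bar X_p$, so $X\cap Z(f)$ is flat of dimension 2. It remains to treat the points of $X^\circ$ and the set $T$.

### 6.3. Primes not dividing $K$

Let $\Gamma_j\subset X^\circ$ be the reduced locus $\Phi=s_j$, defined after inverting the denominators. It is quasi-finite over $\mathbb P^1$, since $x_0,x_1$ have no common zero on its closure.

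By generic smoothness and spreading out, there are a divisor $\mathcal C$ as in Proposition 3.2, containing $x_0=0$, and a multiple $M>1$ of $M_0$, such that over $\mathbb Z[1/M]$:

- $T$ is empty, the $s_j$ are integral, $X$ is smooth, and Lemma 6.2(1) holds;
- $t|_{X^\circ}$ is smooth and each $t|_{\Gamma_j}$ is étale outside $t^{-1}\mathcal C$;
- each $(\Gamma_j\cap t^{-1}\mathcal C)_{\rm red}\to\mathcal C$ is étale.

Neither $\mathcal C$ nor $M$ depends on $K$. From now on $M\mid K$.

**Lemma 6.3.** *Let $p\nmid K$. If every $G-s_j^K$ is nonsingular on $\mathbb P^1$ and on $\mathcal C$ above $p$, then $f$ is nonsingular on $X$ above $p$.*

*Proof.* Off the $\Gamma_j$ we have $\Phi\ne0$, so $(x,x_1,\Phi^K)$ are étale coordinates on the cone. The derivative of $f$ in the last coordinate is 1.

On $\Gamma_j$, the form $f$ is the pullback of $s_j^K-G$. Every point of $\Gamma_j$ lies on a subscheme of $\Gamma_j$ that is étale over $\mathbb P^1$ or over $\mathcal C$. The form $f$ is nonsingular on that subscheme, hence on $X$. ∎

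### 6.4. Primes dividing $K$

**Lemma 6.4.** *There is a power $K_0$ of $M$ with the following property. For every multiple $K$ of $K_0$ and every prime $p\mid K$, some $G$ makes $f$ nonsingular on $X$ above $p$ and nonzero on $T\cap\bar X_p$.*

*Proof.* We take
$$G=x_0^{p-1}x_1G_1^p+G_2^p+pG_3,$$
where $G_1,G_2,G_3$ have degrees $n/p-1$, $n/p$ and $n$. We first choose a finite set $\Xi\subset\mathbb P^1_{\mathbb F_p}$ and the form $G_2$.

If $p\nmid M$, take $\Xi=\mathcal C_p$ and $G_2=0$. Here $n/p\ge K_0D$, so $\deg\Xi<n/p$ when $K_0$ is large.

If $p\mid M$, let $L$ be the largest integer with $p^{L+3}\le n$, and let $\Xi$ consist of all points of degree at most $L$. For large $K_0$ we have $\Xi\supset\Xi_p^0$ and $\deg\Xi\le2p^L\le n/p^2$. By interpolation, choose $G_2$ nonzero on $\Xi_p^0$ and such that $G_2^p\ne\Phi^K$ at every point of $\Theta_p$ above $\Xi\setminus\Xi_p^0$. This is possible because the residue fields at $\Xi\setminus\Xi_p^0$ have more than $b_p$ elements.

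In both cases choose $G_1$ whose zero set modulo $p$ is exactly $\Xi$, filling out its degree with a power of $x_0$. Choose $G_3$ with no zero on $\Xi$. Since $\Phi$ vanishes on $E$, the form $f$ has no zero on $T\cap\bar X_p$ or on $\mathcal N_p\cap t^{-1}\Xi$.

Let $P\in X_p^\circ$ be a closed point with $f(P)=0$, and put $\mathfrak m=\mathfrak m_{X,P}$.

*Suppose $t(P)\in\Xi$.* Then $G_1\in\mathfrak m$ and $\Phi^{K/p}\equiv G_2\pmod{\mathfrak m}$. Since $p\in\mathfrak m$, we get $\Phi^K\equiv G_2^p\pmod{\mathfrak m^2}$. Hence
$$f\equiv-pG_3\pmod{\mathfrak m^2}.$$
As $P\notin\mathcal N_p$, we have $p\notin\mathfrak m^2$. So $f$ is nonsingular at $P$.

*Suppose $t(P)\notin\Xi$.* On $X_p$ we have
$$d(f/x_0^n)=-G_1(1,t)^p\,dt.$$
So $f$ is nonsingular at $P$ unless $dt$ vanishes there. This cannot happen if $p\nmid M$. If $p\mid M$, it forces $P\in\Theta_p\setminus\mathcal N_p$, by the choice of $\Xi_p^0$.

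To handle these last points, vary $G_3\bmod p$ uniformly among the forms with the chosen values on $\Xi$. This does not change $f\bmod p$. For large $L$, every component of $\Theta_p$ has a point above $\Xi\setminus\Xi_p^0$, where $f\ne0$. So the zeros of $f$ on $\Theta_p$ have total degree $O(n)$ by Bézout's theorem. Those above the complement of $\Xi$ have degree greater than $L$, and therefore number $O(n/L)$.

At each such point outside $\mathcal N_p$ we have $p\notin\mathfrak m^2$, so at most one value of $G_3(P)$ makes $f$ singular. That value occurs with probability at most $p^{-L}<p^4/n$. The total probability of failure is $O_p(1/L)$. For large $K_0$ this is less than 1 at each of the finitely many primes $p\mid M$. ∎

**End of the proof.** Let $K_0\mid K$, with $K_0$ large. The conclusion of Lemma 6.4 depends only on $G\bmod p^2$. Choose a class modulo $K^2$ satisfying it for all $p\mid K$. Apply Proposition 3.2 to this class, with $K$ in place of $M$ and with the forms $s_j^K$. By Lemma 6.3, a positive proportion of the forms $G$ give an $f$ that avoids $T$ and is nowhere singular on $X$. The degree $K\deg\Phi$ is an arbitrary multiple of $K_0\deg\Phi$. This proves Theorem A. ∎

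## 7. Arbitrary dimension

The next lemma uses a variant of Poonen's device for decoupling partial derivatives [P].

**Lemma 7.1.** *Let $X$ be a regular arithmetic variety of dimension $m\ge3$, and let $T_0\subset X\setminus T$ be a finite set of closed points. For all large $d$ there is a form $f$ of degree $d$, with no zero on $T$, such that $Y=X\cap Z(f)$ is an arithmetic variety of dimension $m-1$, contains $T_0$, and is regular outside a finite set of closed points disjoint from $T_0$. If $X$ is irreducible, or has reduced fibres, we may require the same of $Y$.*

*Proof.* The scheme $X$ is smooth over some $\mathbb Z[1/M]$. Stratify each remaining fibre by smooth subvarieties, compatibly with its non-smooth locus. Regard each $X_p$ with $p\nmid M$ as a single stratum. We claim that a random form modulo $p$ has infinitely many singular points on some stratum with probability $O(d^mp^{-d})$, uniformly in $p$.

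An infinite singular locus contains a curve. In a standard affine chart, some coordinate $u_1$ has $du_1\ne0$ on that curve. At a general point of the curve, other affine coordinates complete $u_1$ to étale coordinates $u_1,\dots,u_l$ on the stratum. There are boundedly many choices, so fix one and work on the open set where these coordinates are étale. Write the dehomogenized form as
$$f=f_0+g_1(u_1)+\sum_{i=2}^l u_ig_i(u_1),$$
with $f_0$ and the $g_i$ independent and uniform, $\deg f_0\le d$ and $\deg g_i<d$.

Impose successively $\partial_2f=0,\dots,\partial_lf=0$, and finally $f=0$. Each equation contains an additive term $g_i(u_1)$ that is absent from the earlier equations. By Bézout's theorem, the earlier equations define $O(d^{l-1})$ irreducible components. On a component where $u_1$ is nonconstant, the new equation holds identically with probability at most $p^{-d}$. If none of these events occurs, each equation lowers the dimension of all components on which $u_1$ is nonconstant. After $l$ equations none remain. This proves the claim.

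Over $\bar{\mathbb Q}$, the pairs $(P,f)$ with $f$ singular at $P$ form a variety of dimension one less than the space of forms. So the forms with infinite singular locus have codimension at least 2. A fixed positive proportion of forms avoid $T$ and vanish nonsingularly at $T_0$.

For large $d$, Lemma 2.1 therefore gives such a form with finite singular locus on every stratum. By Zariski density and the classical Bertini theorems, we may take $Y_{\mathbb Q}$ smooth, and irreducible if $X$ is. Then $Y$ is smooth above almost all primes, so it has finitely many non-regular points.

The form $f$ vanishes on no positive-dimensional component of a stratum. Hence $Y$ is flat, with Cohen–Macaulay fibres of dimension $m-2$. If $X_p$ is reduced, the non-smooth locus of $Y_p$ has dimension at most $m-3$, so $Y_p$ is reduced. ∎

**Proof of Theorem C.** Apply Lemma 7.1 repeatedly. After each cut, replace the variety by its regular locus and put its finitely many non-regular points into the next set $T$. The next hypersurface avoids them. For (1), stop in dimension 2 and apply Theorem B. An integral regular curve that is projective and flat over $\mathbb Z$ is $\operatorname{Spec}\mathcal O_L$ for a number field $L$. For (2), stop in dimension 3 and apply Theorem A. ∎

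**Proof of Theorem D.** We follow the argument of [GK, Theorem 3.4]. Suppose $X$ satisfies $(R_a+S_b)$. By [GK, Lemma 3.1], only finitely many points $P\in X$ satisfy
$$\operatorname{depth}\mathcal O_{X,P}=b<\dim\mathcal O_{X,P}.$$
Choose $T$ meeting the closure of each such point, each component of $X$, and each component of $X_{\rm sing}$. Apply Lemma 7.1 to $X_{\rm reg}$, or Theorem B if $m=2$. Let $Y$ be the resulting section of $X$.

Then $Y$ is a Cartier divisor. At each of its points, $X$ is Cohen–Macaulay or has depth at least $b+1$. So $Y$ satisfies $S_b$.

The set $Y\cap X_{\rm sing}$ has codimension at least $a+1$ in $Y$. If $m=2$, there are no other non-regular points. If $m\ge3$, the others are closed points, of codimension $m-1\ge a+1$. So $Y$ satisfies $R_a$. Normality is the case $(a,b)=(1,2)$. ∎

## References

[A] P. Autissier, *Points entiers et théorèmes de Bertini arithmétiques*, Ann. Inst. Fourier 51 (2001); corrigendum, 52 (2002).

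[B] G. V. Belyi, *On Galois extensions of a maximal cyclotomic field*, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

[B+] B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).

[BSW] M. Bhargava, A. Shankar, Xiaoheng Wang, *Squarefree values of polynomial discriminants II*, Forum Math. Pi 13 (2025); arXiv:2207.05592.

[C] F. Charles, *Arithmetic ampleness and an arithmetic Bertini theorem*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[G] O. Gabber, *On space filling curves and Albanese varieties*, Geom. Funct. Anal. 11 (2001).

[GK] M. Ghosh, A. Krishna, *Bertini theorems revisited*, J. London Math. Soc. 108 (2023); arXiv:1912.09076.

[GLL] O. Gabber, Q. Liu, D. Lorenzini, *Hypersurfaces in projective schemes and a moving lemma*, Duke Math. J. 164 (2015).

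[JS] U. Jannsen, S. Saito, *Bertini theorems and Lefschetz pencils over discrete valuation rings, with applications to higher class field theory*, J. Algebraic Geom. 21 (2012).

[K] K. S. Kedlaya, *A construction of polynomials with squarefree discriminants*, Proc. Amer. Math. Soc. 140 (2012).

[O] OpenAI, *Squarefree values of quartics and power-free values of polynomials*, preprint, September 2026, github.com/openai/math.

[P] B. Poonen, *Bertini theorems over finite fields*, Ann. of Math. 160 (2004).

[Pa] K. H. Paranjape, *A geometric characterization of arithmetic varieties*, arXiv:math/0111091.

[W] Xiaozong Wang, *On the Bertini regularity theorem for arithmetic varieties*, J. Éc. polytech. Math. 9 (2022); arXiv:2002.11179.
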